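\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\one}{{\bf 1}}
\newcommand{\inv}{^{-1}}
\newcommand{\type}[1]{^{[#1]}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\Wb}{\overline W}

\begin{document}

\title[Triple product sets and systems of finite order]
{Triple product sets and systems of finite order for general groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in any countably infinite amenable group, a set of positive
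density along a two-sided F\o lner sequence contains a product of three
infinite sets. This answers a question of Kra, Moreira, Richter and
Robertson. The proof uses no nilpotent structure: it is based on a
joining of the six measures on parallelepipeds obtained by averaging the
three edges in all possible orders. We also prove that a minimal system of
finite order is uniquely ergodic whatever the acting group, answering a
question of Glasner, Gutman and Ye.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Product sets}
Host, Kra and Maass~\cite{HKM} characterized inverse limits of nilsystems
by a closing property of their dynamical parallelepipeds. Their proof
passes between measure and topology through the continuity of dual
functions. Continuity of this kind allows one to use a measure on
parallelepipeds at a \emph{prescribed} point, and it has since become the
main tool for finding infinite configurations in sets of positive density.

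Moreira, Richter and Robertson~\cite{MRR} proved the conjecture of Erd\H os
that a set of integers of positive density contains a sum of two infinite
sets, and they obtained the same result in all countable amenable groups
(see also Host~\cite{Ho}). Sums of $k$ infinite sets were found by Kra,
Moreira, Richter and Robertson~\cite{KMRR1} in $\Z$, using parallelepipeds
and topological pronilfactors, and by Ackelsberg, Jamneshan and
Shalom~\cite{AJS} in countable abelian groups. Whether three factors can be
found in every amenable group is Question~5.19 of~\cite{KMRR2}, and it is
listed as open in~\cite{AJS}. Our main result answers it.

\begin{theorem}\label{th:main}
Let $G$ be an infinite group with a two-sided invariant mean $m$, and let
$A\subset G$ satisfy $m(A)>0$. Then there exist infinite sets
$B_1,B_2,B_3\subset G$ such that $B_1B_2B_3\subset A$.

In particular, this holds if $G$ is countable and $A$ has positive upper
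density along a two-sided F\o lner sequence.
\end{theorem}

Question~5.20 of~\cite{KMRR2} concerns one-sided F\o lner sequences. A short
example in the Appendix shows that the statement then fails, even for two
factors. The problem is posed in~\cite{AJS} for any number of factors; we
do not settle it for four or more.

\subsection{Systems of finite order}
Let a group $G$ act by homeomorphisms on a compact metric space $X$. We
write $[d]=\{1,\dots,d\}$ and index the coordinates of $X^{2^d}$ by the
subsets $\epsilon$ of $[d]$. An element $g\in G$ acts on $X^{2^d}$
diagonally, and also, for $i\in[d]$, by the \emph{face transformation}
which applies $g$ to the coordinates with $i\in\epsilon$ and fixes the
others. The set $\QQ\type d$ of \emph{parallelepipeds} is the smallest
closed set containing the diagonal and invariant under all these maps.

\begin{definition}
The system is \emph{of order $d$} if it has a dense orbit and two elements
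of $\QQ\type{d+1}$ never differ in exactly one coordinate.
\end{definition}

For $G=\Z$, these systems are the inverse limits of minimal $d$-step
nilsystems~\cite{HKM}, and so they are uniquely ergodic. This description
was extended in~\cite{GMV} to groups with a dense compactly generated
subgroup. Glasner, Gutman and Ye~\cite[Question 10.3]{GGY} asked if unique
ergodicity holds without such a hypothesis. For countable abelian groups it
was recently proved in~\cite{AJS}, building on the structure theorem
of~\cite{CGS}. We remove all assumptions on the group.

\begin{theorem}\label{th:ue}
For every group $G$ and every $d\geq1$, a $G$-system of order $d$ has
exactly one invariant probability measure.
\end{theorem}

\subsection{Averaging in different orders}
Both proofs average over the edges of a parallelepiped, one edge after
another. For Theorem~\ref{th:ue}, a single order suffices. For
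Theorem~\ref{th:main}, the three factors of a product $abc$ can be chosen in
any order, and so six iterated means must be handled together.

In a nonabelian group these means can differ. Let $G$ be the group of
finitely supported permutations of $\N$, let $m$ be a limit of the uniform
measures on the finite symmetric groups, and let $f(g)=1$ if $g\inv(1)$ is
even and $f(g)=0$ otherwise. Then
$$
m_am_b\,f(a)f(ab)=1/4\quad\text{and}\quad m_bm_a\,f(a)f(ab)=1/2\ .
$$
We therefore keep the six measures distinct and glue them along their
common faces. The main step shows that, in the resulting space, the event
that $abc\in A$ for all six orders has positive probability. The only
property of this event that we use is its invariance under
$(a,b,c)\mapsto(ag\inv,gbh\inv,hc)$.

In place of characteristic factors we use independent samples of the
variables. This device comes from the theory of exchangeable
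arrays~\cite{Ka} and from its use in hypergraph regularity~\cite{Ta}. Its
advantage here is that the approximations it produces retain the above
invariance exactly.

\subsection{Guide to the paper}
Section~\ref{sec:cones} introduces the spaces associated with iterated means
and reduces Theorem~\ref{th:main} to a positivity statement.
Section~\ref{sec:two} proves an inequality for two variables.
In Section~\ref{sec:three}, we glue the six orders and prove positivity.
Theorem~\ref{th:ue} is proved in Section~\ref{sec:ue}, which only needs
Section~\ref{sec:background} and Definition~\ref{def:cone}.

\section{Background}\label{sec:background}

\subsection{Means}
Until the end of Section~\ref{sec:three}, $G$ is an infinite group with
identity $1$ and $m$ is a two-sided invariant mean on $G$. Thus $m$ vanishes
on finite sets. We write $m_x$ for the mean in the variable $x$. The mean of
a bounded map with values in a Hilbert space is taken in the weak sense.

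A matrix coefficient of a unitary representation of $G$ is the sum of an
almost periodic function and a function $u$ with $m(|u|^2)=0$. This standard
fact follows from the decomposition of the representation into its compact
and weakly mixing parts.

\subsection{Probability spaces}
By a \emph{space} $Z$ we mean a probability space modulo null sets,
identified with the real algebra $L^\infty(Z)$ and its integral. No
separability is assumed. Every state on a commutative unital $C^*$-algebra
defines a space. We write $Z\subset W$ if $Z$ is a factor of $W$, and
$Z_1\vee Z_2$ for the factor generated by $Z_1$ and $Z_2$; this is written
$Z_1\otimes Z_2$ when they are independent. \emph{Independent over $Z$}
means conditionally independent given $Z$.

If $Z$ is a factor of both $W$ and $W'$, the relatively independent joining
$W\times_ZW'$ is defined by $\int ww'=\int\E(w|Z)\,\E(w'|Z)$. Passing from
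$W$ to this space is called \emph{attaching $W'$ along $Z$}. In quotients of
conditional expectations, we set $0/0=0$.

\subsection{Multiple averages}
The next result is only used for Theorem~\ref{th:ue}. A sequence of nonempty
finite sets $\Phi_N$ in a group is \emph{left F\o lner} if
$|g\Phi_N\,\Delta\,\Phi_N|/|\Phi_N|\to0$ for every $g$.

\begin{theorem}[Zorin-Kranich~\cite{ZK}; see also Austin~\cite{Au}]
\label{th:ZK}
Let $T_1,\dots,T_k$ be commuting measure preserving left actions of a
countable amenable group on a standard probability space, and let
$F_1,\dots,F_k$ be bounded measurable functions. For every left F\o lner
sequence, the averages
$$
\frac1{|\Phi_N|}\sum_{g\in\Phi_N}\prod_{r=1}^kF_r\circ T_1^g\cdots T_r^g
$$
converge in $L^2$.
\end{theorem}

\section{Cones: first properties}\label{sec:cones}

\subsection{Definition}

\begin{definition}\label{def:cone}
The \emph{cone} $CZ$ over a space $Z$ is the space defined by the algebra of
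bounded maps $\Phi\colon G\to L^\infty(Z)$ with the integral
$m_x\int\Phi(x)$. We write $C_xZ$ when the new variable is called $x$.
\end{definition}

Each element of $L^\infty(CZ)$ is an $L^2$-limit of such maps with the same
bound. The constant maps make $Z$ a factor of $CZ$, and $Z\subset W$ implies
$CZ\subset CW$. For a bounded map $\Phi\colon G\to L^\infty(W)$, the
definition gives
\begin{equation}\label{eq:cond}
\E(\Phi|W)=m_x\Phi(x)\quad\text{and}\quad
\E(\Phi|CZ)(x)=\E(\Phi(x)|Z)\ .
\end{equation}
It follows that $CZ$ and $W$ are independent over $Z$. It also follows that
if some extensions of $Z$ are independent over $Z$, then their cones are
independent over $CZ$.

\begin{lemma}\label{lem:faces}
Assume that $Z\subset Z_1,Z_2\subset W$ and that $Z_1,Z_2$ are independent
over $Z$. For $u_i\in L^\infty(CZ_i)$, we have
$$
\E(u_1u_2|CZ\vee W)=\E(u_1|CZ\vee Z_1)\,\E(u_2|CZ\vee Z_2)\ .
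$$
\end{lemma}

\begin{proof}
Write $\bar u_i=\E(u_i|CZ\vee Z_i)$. Since a function on $CZ$ can be absorbed
in $u_1$, it suffices to check that $\int u_1u_2w=\int\bar u_1\bar u_2w$ for
$w\in L^\infty(W)$. On both sides $w$ can be replaced by
$\E(w|Z_1\vee Z_2)$, and so we can assume that $w=w_1w_2$ with
$w_i\in L^\infty(Z_i)$. Both sides are then equal to
$\int\E(u_1w_1|CZ)\,\E(u_2w_2|CZ)$.
\end{proof}

\subsection{Sampling}

\begin{lemma}\label{lem:sample}
Assume that $Z\subset W_0,Z^*\subset W^*$ and that $W_0,Z^*$ are independent
over $Z$. Assume that $Z^*$ contains copies $W_1,W_2,\dots$ of the extension
$W_0$ of $Z$ that are independent over $Z$. Let $\Phi_0\in L^\infty(CW_0)$
and let $\Phi_s$ be its copy on $CW_s$. Then
$$
\E(\Phi_0|CZ^*\vee W^*)=\E(\Phi_0|CZ\vee W_0)\ ,
$$
and this function is measurable with respect to $W^*$ and the functions
$\Phi_s$, $s\geq1$.
\end{lemma}

\begin{proof}
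Let $\bar\Phi$ be the right hand side. By Lemma~\ref{lem:faces},
$\int\Phi_0uw=\int\bar\Phi uw$ for $u\in L^\infty(CZ^*)$ and
$w\in L^\infty(W^*)$, and this is the equality.

Let $\CT\subset CZ$ be generated by $Z$ and the functions $\E(\Phi_0w|CZ)$,
$w\in L^\infty(W_0)$. By conditional independence, such a function is the
$L^2$-limit of $\frac1n\sum_{s=1}^n\Phi_sw_s$, where $w_s$ is the copy of
$w$. So it suffices to show that $\bar\Phi$ is measurable with respect to
$\CT\vee W_0$. This holds because, for $u\in L^\infty(CZ)$ and
$w\in L^\infty(W_0)$,
$$
\int\bar\Phi\,uw=\int\bar\Phi\,\E(u|\CT)\,w
=\int\bar\Phi\;\E(uw|\CT\vee W_0)\ .
$$
The last equality uses the independence of $CZ$ and $W_0$ over $Z$.
\end{proof}

\subsection{Models and infinite product sets}
We use three variables $a,b,c$. Let $\Omega_a$ be the cone $C_a$ over the
one point space, and set $\Omega_{ab}=C_a\Omega_b$,
$\Omega_{abc}=C_a\Omega_{bc}$, and similarly for the other orders. For each
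order $\sigma$ of the variables, a bounded function $F$ on $G^3$ defines an
element $F_\sigma$ of $L^\infty(\Omega_\sigma)$. For example,
$\int F_{bca}=m_bm_cm_aF(a,b,c)$.

\begin{definition}
A \emph{model} is a space $X$ containing the six spaces $\Omega_\sigma$ as
factors, in such a way that:
\begin{enumerate}
\item if $F$ depends on only two variables, then the element $F_\sigma$ of
$L^\infty(X)$ depends only on the order of these two variables in $\sigma$;
\item if $x$ is one of the variables and $\tau,\tau'$ are the orders of the
other two, then $\Omega_{x\tau}$ and $\Omega_{x\tau'}$ have the same joint
distribution in $X$ as in $C_x(\Omega_\tau\vee\Omega_{\tau'})$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:greedy}
Let $X$ be a model and let $F\colon G^3\to\{0,1\}$ satisfy
\begin{equation}\label{eq:positive}
\int_X\prod_\sigma F_\sigma>0\ .
\end{equation}
Then $F=1$ on $B_1\times B_2\times B_3$ for some infinite sets $B_1,B_2,B_3$.
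\end{proposition}

\begin{proof}
For $x\in G$, set $F^x(a,b,c)=F(a,b,c)F(x,b,c)$. We claim that $F^x$
satisfies~\eqref{eq:positive} for infinitely many $x$. Write
$Q=\prod_\sigma F_\sigma$ and
$P(x)=F(x,\cdot,\cdot)_{bc}\,F(x,\cdot,\cdot)_{cb}$. By the first property of
a model, $\prod_\sigma F^x_\sigma=QP(x)$. By the second property
and~\eqref{eq:cond}, $m_xP(x)$ is a conditional expectation of
$F_{abc}F_{acb}$. It is therefore positive almost everywhere on the set where
$Q=1$. Thus $m_x\int QP(x)>0$, and the claim follows.

The same argument applies to the other two variables. We apply it to the
three variables in turn, infinitely often, each time replacing $F$ by the new
function and choosing an element that has not been used. Let $B_i$ be the set
of elements chosen for the $i$-th variable. After any number of steps, the
current function is not identically zero, and it has $F(x_1,x_2,x_3)$ as a
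factor whenever the $x_i\in B_i$ have already been chosen. Hence all these
values are equal to $1$.
\end{proof}

From now on we write
$$
f=\one_A\ ,\qquad\delta=m(A)>0\ ,\qquad F(a,b,c)=f(abc)\ .
$$
Theorem~\ref{th:main} is reduced to the following statement, proved in
Section~\ref{sec:three}.

\begin{theorem}\label{th:positive}
There exists a model in which this function $F$ satisfies~\eqref{eq:positive}.
\end{theorem}

\section{Two variables}\label{sec:two}

\subsection{Symmetries}
The group $\Gamma=G\times G$ acts on $G^3$ by
$$
(g,h)\cdot(a,b,c)=(ag\inv,\ gbh\inv,\ hc)\ .
$$
Its orbits are the level sets of the product $abc$, and it is transitive on
the values of any two of the variables. It preserves $m$ in each variable.
Thus it acts on every space built from these variables by cones and
relatively independent joinings, by the rule
$(\gamma\Phi)(x)=\gamma(\Phi(\gamma\inv x))$. A map $\Phi$ of some of the
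variables is \emph{equivariant} if $\Phi(\gamma x)=\gamma\Phi(x)$ for every
$x$ and $\gamma$.

\begin{lemma}\label{lem:swap}
Let $\Psi$ be a bounded equivariant map from $G^3$ to the space of a unitary
representation of $\Gamma$. Its iterated mean over the three variables does
not depend on their order. The same holds for the mean over two variables,
when the third is fixed.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be $\Gamma$ in the first case, and the stabilizer of the fixed
value in the second. Each iterated mean is a $\Gamma'$-invariant vector, and
so it is determined by its inner products with $\Gamma'$-invariant vectors
$\xi$. For such a vector, $\langle\Psi(a,b,c),\xi\rangle$ has the form
$u(abc)$, and all its iterated means are equal to $m(u)$.
\end{proof}

\subsection{Split maps}
Let $Y$ be a space and set
$$
M_1=C_aC_bY\ ,\qquad M_2=C_bC_aY\ ,\qquad M_0=C_aY\times_YC_bY\ .
$$
Then $M_0$ is a factor of both $M_1$ and $M_2$. A bounded map
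$H\colon G^2\to L^\infty(Y)$ defines elements $H_1\in L^\infty(M_1)$ and
$H_2\in L^\infty(M_2)$. We say that $H$ is \emph{split} if $H_1$ and $H_2$
are the same element of $L^\infty(M_0)$; we then denote this element by $H$.
The split maps form a uniformly closed algebra containing the maps of one
variable. A split map remains split when $Y$ is replaced by an extension.

\begin{lemma}\label{lem:split}
If $Y\subset Y'$ and $u,v\colon G\to L^\infty(Y')$ are bounded, then
$H(a,b)=\E(u(a)v(b)|Y)$ is split.
\end{lemma}

\begin{proof}
Assume that $|u|,|v|\leq1$. Let $R\colon G^2\to L^\infty(Y)$ be bounded by
$2$ and set $k(a',a)=m_bR(a',b)R(a,b)$. By the Cauchy--Schwarz inequality in
$L^2(C_bY')$,
$$
\Bigl|\int R_1H_1\Bigr|^2\leq\norm{m_au(a)R(a,\cdot)}_2^2
\leq\Bigl(m_{a'}m_a\int k(a',a)^2\Bigr)^{1/2} .
$$
For fixed $a'$, the quantity $m_a\int k(a',a)^2$ is the integral of $R_1$
against $k(a',a)R(a',b)$, which is a function on $M_0$ bounded by $8$. Hence
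$$
\Bigl|\int R_1H_1\Bigr|^4\leq8\,\norm{\E(R_1|M_0)}_1\ .
$$
Letting $R_1$ tend to $H_1-\E(H_1|M_0)$, we find that $H_1$ is measurable
with respect to $M_0$. By symmetry, so is $H_2$. For bounded
$u',v'\colon G\to L^\infty(Y)$, the integrals of $H_1$ and of $H_2$ against
$u'(a)v'(b)$ are both equal to $\int_{Y'}m(uu')\,m(vv')$. Thus $H_1=H_2$.
\end{proof}

\subsection{An inequality between the two orders}
When $Y$ is a point and $\Lambda=1$, the next proposition expresses the
correlation between the left and the right almost periodic parts of a
function, on which the result of~\cite{MRR} for two factors rests. We need a
version with parameters and weights.

\begin{proposition}\label{prop:two}
Assume that $\Gamma$ acts on $Y$. Let $H,\Lambda\colon G^2\to L^\infty(Y)$ be
bounded maps of $(a,b)$, equivariant under $G\times\{1\}$, with $\Lambda$
nonnegative and split. Then
$$
\Bigl(\int_{M_1}\Lambda H_1\Bigr)^2\leq
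\int_{M_0}\Lambda\cdot\int_{M_0}\Lambda\,\E(H_1|M_0)\,\E(H_2|M_0)\ .
$$
\end{proposition}

\begin{proof}
For bounded equivariant maps $K,K'$, set
$$
[K,K']=\int\E(K_1|M_0)\,\E(K'_2|M_0)\ .
$$
We show that this bilinear form is symmetric and nonnegative. The
proposition is then the Cauchy--Schwarz inequality for $\Lambda^{1/2}H$ and
$\Lambda^{1/2}$. Composing with step functions, we can assume that $K$ and
$K'$ take finitely many real values.

Let $Y^*$ be the joining, independent over $Y$, of copies $C_{b_s}Y$,
$s\geq1$, of $C_bY$, and let $W^*=C_bY\times_YY^*\subset C_bY^*$. For
$n\geq1$, consider the list of the values $K(a,b_s)$ and $K'(a,b_s)$ for
$s\leq n$. Let $\one_\theta(a)\in L^\infty(Y^*)$ be the indicator of the
event that this list equals $\theta$, and let $p_\theta=m_a\one_\theta(a)$.
The conditional expectation of $K_1$ given $W^*$ and the list is
$$
\sum_\theta p_\theta\inv\,\one_\theta(a)\;
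m_{a'}\bigl(\one_\theta(a')K(a',\cdot)\bigr)\ .
$$
By Lemma~\ref{lem:sample} and the martingale theorem, it converges to
$\E(K_1|M_0)$ in $L^2$ as $n\to\infty$. This remains true with $p_\theta\inv$
replaced by the bounded invariant function
$q_\theta=(p_\theta+\varepsilon_n)\inv$, provided that $\varepsilon_n>0$
tends to $0$ quickly enough.

These functions live on $C_aY^*\times_{Y^*}W^*$, which is also a factor of
$C_bC_aY^*$. By Lemma~\ref{lem:faces} with $u_2=1$, the conditional
expectation of $K_2'$ on this factor is $\E(K_2'|M_0)$. Write
$K^\theta(b)=m_a\one_\theta(a)K(a,b)$, and similarly for $K'$. We obtain
$$
[K,K']=\lim_{n\to\infty}\sum_\theta m_{a'}m_b
\int_{Y^*}q_\theta\,\one_\theta(a')\,K(a',b)\,K'^{\,\theta}(b)\ .
$$
By equivariance, the last integral depends only on $a'b$. The two means can
therefore be exchanged, giving
$$
[K,K']=\lim_{n\to\infty}\sum_\theta m_b
\int_{Y^*}q_\theta\,K^\theta(b)\,K'^{\,\theta}(b)\ .
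$$
This expression is symmetric, and it is nonnegative when $K=K'$.
\end{proof}

\section{Three variables}\label{sec:three}

We first outline the proof of Theorem~\ref{th:positive}. The variable $c$ is
compared with a fixed element $c_0$. Proposition~\ref{prop:two} allows us to
require $abc_0\in A$ for both orders of $a$ and $b$, together with $abc\in A$
for the two orders in which $c$ comes last. The other four orders are
obtained by forcing $c$ and $c_0$ to behave in the same way on a large
sample.

\subsection{Construction of the model}
Let $L=\Omega_{ab}\times_{\Omega_a\otimes\Omega_b}\Omega_{ba}$. Take
independent copies $\Omega_{a_s}$ of $\Omega_a$ and $\Omega_{b_t}$ of
$\Omega_b$, for $s,t\geq0$. For each pair $(s,t)$, attach a copy $L_{st}$ of
$L$ along $\Omega_{a_s}\otimes\Omega_{b_t}$. Call the resulting space $W$.
We identify $L$ with $L_{00}$, and so $\Omega_a=\Omega_{a_0}$ and
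$\Omega_b=\Omega_{b_0}$; the other indices form the sample. Set
$$
Z=\bigvee_{s,t\geq1}L_{st}\ ,\qquad
W_a=\bigvee_{s\geq0,\,t\geq1}L_{st}\ ,\qquad
W_b=\bigvee_{s\geq1,\,t\geq0}L_{st}\ .
$$
Then $Z$ is independent of $L$, and $W_a,W_b$ are independent over $Z$.
Inside $C_cW$, set
$$
Y=C_cZ\ ,\qquad S=\Omega_a\otimes\Omega_b\otimes Y\ ,
$$
$$
\Wb=Y\vee W\ ,\qquad\Wb_a=Y\vee W_a\ ,\qquad\Wb_b=Y\vee W_b\ .
$$
The notation $M_0,M_1,M_2$ now refers to this space $Y$.

Let $X_0$ be obtained from $C_cW$ by attaching $C_aY$ along
$\Omega_a\otimes Y$ and $C_bY$ along $\Omega_b\otimes Y$. It contains
$M_0=C_aY\vee C_bY$, and $\Gamma$ acts on it. We have:
\begin{itemize}
\item[$(*)$] The six factors
$$
\Omega_{ab},\ \Omega_{ba};\qquad C_aY,\ C_cW_a;\qquad C_bY,\ C_cW_b
$$
are independent over $S$. Conditional expectation on $S$ maps the three
pairs to $\Omega_a\otimes\Omega_b$, $\Omega_a\otimes Y$ and
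$\Omega_b\otimes Y$, respectively.
\end{itemize}
Indeed, for $C_aY$ and $C_bY$ this holds by construction.
Lemma~\ref{lem:faces} allows us to replace $C_cW_a,C_cW_b$ by $\Wb_a,\Wb_b$.
Since $Y$ and $W$ are independent over $Z$, we are then reduced to the same
statement for $\Omega_{ab},\Omega_{ba},W_a,W_b$ over
$\Omega_a\otimes\Omega_b\otimes Z$, which follows from the definition of $W$.

Set $K_a=C_aY\vee C_cW_a$ and $K_b=C_bY\vee C_cW_b$. Apply
Lemma~\ref{lem:faces} to the independent factors $Y$ and $\Omega_b$ of $K_b$
and compare with $(*)$. We see that $K_b$, $C_aY$ and $\Omega_{ab}$ have the
same joint distribution in $C_aK_b$ as in $X_0$. We can thus attach $C_aK_b$
to $X_0$ along $K_b\vee C_aY\vee\Omega_{ab}$. In the same way we attach
$C_bK_a$ along $K_a\vee C_bY\vee\Omega_{ba}$. Call the resulting space $X$.
The inclusions
$$
\Omega_{abc},\Omega_{acb}\subset C_aK_b\ ,\qquad
\Omega_{bac},\Omega_{bca}\subset C_bK_a\ ,\qquad
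\Omega_{cab},\Omega_{cba}\subset C_cW
$$
make $X$ a model: each space of two variables lies in the factors along
which we glued, and two orders with the same first letter lie in a common
cone. We also have $M_1\subset C_aK_b$ and $M_2\subset C_bK_a$. Writing
$$
\partial=C_cW_a\vee C_cW_b\vee W\ ,
$$
the construction and $(*)$ give:
\begin{itemize}
\item[(X1)] $C_aK_b$ and $C_bK_a$ are independent over $M_0$;
\item[(X2)] $C_aK_b\vee C_bK_a$ and $C_cW$ are independent over $\partial$;
\item[(X3)] $M_0$ and $C_cW$ are independent over $S$.
\end{itemize}

\subsection{Information contained in the sample}
For $c\in G$, let $P(c)\in L^\infty(L)$ be the product
$F(\cdot,\cdot,c)_{ab}\,F(\cdot,\cdot,c)_{ba}$, and let $P_{st}(c)$ be its
copy on $L_{st}$. These maps are equivariant, take the values $0$ and $1$,
and define functions $P_{st}$ on $C_cW$. In particular,
$P_{00}=F_{cab}F_{cba}$. Let $\CS\subset\partial$ be generated by $W$ and the
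functions $P_{st}$ with $(s,t)\neq(0,0)$.

\begin{lemma}\label{lem:array}
\begin{enumerate}
\item We have $\E(P_{00}|\partial)=\E(P_{00}|\CS)$.
\item For $\psi\in L^\infty(\CS)$, the function $\E(\psi|\Wb)$ is measurable
with respect to $W$ and the functions $P_{st}$, $s,t\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Add a new row and a new column to the array, both indexed by $0'$, and
let $\CS^+$ be the analog of $\CS$ for the larger array. A relabeling of the
nonzero indices shows that $\E(P_{00}|\CS^+)$ and $\E(P_{00}|\CS)$ have the
same $L^2$-norm. As $\CS\subset\CS^+$, they are equal. Thus
$R=P_{00}-\E(P_{00}|\CS)$ is orthogonal to $L^2(\CS^+)$.

Let $w\in L^\infty(W)$, and let $u$ and $u'$ be functions on $C_cW_a$ and
$C_cW_b$ bounded by $1$. For $i,j\in\{0,0'\}$, let $(Rw)^{ij}$ be the copy of
$Rw$ in which row $0$ is replaced by row $i$ and column $0$ by column $j$.
Then
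$$
\Bigl|\int Rw\,uu'\Bigr|^4\leq\int\prod_{i,j\in\{0,0'\}}(Rw)^{ij}\ .
$$
Indeed, for bounded maps of $c$ this follows for each $c$ from two
applications of the Cauchy--Schwarz inequality over $Z$, since the four
spaces $L_{ij}$ are independent given the rest of the array; we then take
the mean in $c$ and pass to $L^2$-limits. The three factors with
$(i,j)\neq(0,0)$ are $\CS^+$-measurable, and so the right hand side vanishes.
Hence $R$ is orthogonal to $L^2(\partial)$.

(2) By density, we can assume that $\psi$ is a product of some $P_{st}$ with
$s,t\leq n$ and of a function on $W_0=\bigvee_{0\leq s,t\leq n}L_{st}$. We
apply Lemma~\ref{lem:sample} to $W_0$, viewed as an extension of
$\bigvee_{1\leq s,t\leq n}L_{st}$, with $Z^*=Z$ and $W^*=W$. The $r$-th copy
of $W_0$ is obtained by replacing the index $0$ by $n+r$.
\end{proof}

\subsection{A kernel comparing $c$ with $c_0$}
Fix $N\geq1$. For $a,b,c\in G$, define three random lists on $Z$ by
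\begin{gather*}
\beta(a,c)=\bigl(f(ab_tc)\bigr)_{1\leq t\leq N}\ ,\qquad
\beta'(b,c)=\bigl(f(a_sbc)\bigr)_{1\leq s\leq N}\ ,\\
\zeta(c)=\bigl(P_{st}(c)\bigr)_{1\leq s,t\leq N}\ .
\end{gather*}
Let $\Theta$ be the finite set of possible values of $(\beta,\beta',\zeta)$.
For $\theta\in\Theta$, let $\one_\theta(a,b,c)\in L^\infty(Z)$ be the
indicator of the value $\theta$ and let $p_\theta(a,b)=m_c\one_\theta(a,b,c)$.
Define $\Lambda(a,b,c_0)\in L^\infty(Y)$ to be the map
$$
c\mapsto\sum_{\theta\in\Theta}
\frac{\one_\theta(a,b,c_0)\,\one_\theta(a,b,c)}{p_\theta(a,b)+1/|\Theta|}\ .
$$
The map $\Lambda$ is bounded, nonnegative and equivariant, and
\begin{equation}\label{eq:markov}
\E(\Lambda(a,b,c_0)|Z)\leq1\ ,\qquad m_{c_0}\Lambda(a,b,c_0)\leq1\ .
\end{equation}
Each $\one_\theta$ is the product of a map not involving $b$ and a map not
involving $a$. By Lemma~\ref{lem:split}, $p_\theta$ is split, and hence so is
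$\Lambda$ for each fixed $c_0$. We denote by $\Lambda_{c_0}$ the resulting
function on $M_0\subset X$.

The bound on $\Lambda$ grows with $N$. The next lemma shows that $\Lambda$
nevertheless does not amplify an error that involves only one of $c$ and
$c_0$.

\begin{lemma}\label{lem:marginal}
Let $\psi$ be bounded and nonnegative.
\begin{enumerate}
\item If $\psi$ is a function on $\Wb$, then
$m_{c_0}\int_X\Lambda_{c_0}\psi\leq\int\psi$.
\item If $\psi$ is a function on $\Wb_b$ and $a\in G$, then
$m_{c_0}\int_{K_b}\Lambda(a,\cdot,c_0)\,\psi\leq\int\psi$.
\end{enumerate}
If $\psi$ is a function on $W$ in \textup{(1)}, or on $W_b$ in \textup{(2)},
then the bound holds for each $c_0$. The same statements hold with the roles
of $a$ and $b$ exchanged.
\end{lemma}

\begin{proof}
By (X3) and $(*)$, we can replace $\psi$ by its conditional expectation on
$S$ in~(1), and on $\Omega_b\otimes Y$ in~(2). If $\psi$ is a function on $W$
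or $W_b$, this expectation lives on $\Omega_a\otimes\Omega_b\otimes Z$ or
$\Omega_b\otimes Z$, and the bound for each $c_0$ follows from the first
inequality in~\eqref{eq:markov}.

For the general case, we claim that for fixed $a,c_0$ and $y\in L^\infty(Y)$,
the function $b\mapsto\int\Lambda(a,b,c_0)\,y$ is a uniform limit of matrix
coefficients. Approximating $t\mapsto(t+1/|\Theta|)\inv$ by polynomials on
$[0,1]$, it suffices to consider
$$
\int_Yy\;\one_\theta(a,b,c_0)\,\one_\theta(a,b,\cdot)\,p_\theta(a,b)^r\ .
$$
This is the integral of a product over the joining of $r+1$ copies of $Y$,
independent over $Z$. The variable $b$ enters only through factors that are
functions of $\beta'$, and $\beta'(b,c)$ is the image of $\beta'(1,c)$ under
$(b,1)\in\Gamma$, which fixes $c$. So the integral is a matrix coefficient in
$b$, proving the claim. The same holds in the variable $a$, since
$\beta(a,c)$ is the image of $\beta(1,c)$ under $(a\inv,1)$.

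Let $\CA_a\subset\Omega_a$ and $\CA_b\subset\Omega_b$ be generated by the
almost periodic functions, and let $\lambda=m_{c_0}\E(\Lambda_{c_0}|S)$. By
the claim, $\int\Lambda_{c_0}\,u(a)\,v(b)\,y$ vanishes if $\E(v|\CA_b)=0$, as
we see by computing in $M_1$. It also vanishes if $\E(u|\CA_a)=0$, as we see
by computing in $M_2$. Thus $\lambda$ is measurable with respect to
$\CA_a\otimes\CA_b\otimes Y$.

If $\pi,\pi'$ are finite dimensional unitary representations of $G$, the map
$$
(a,b,c_0)\mapsto\pi(a)\otimes\pi'(b)\otimes\Lambda(a,b,c_0)
$$
is equivariant, where $\Gamma$ acts on matrices by left and right
multiplication. Thus Lemma~\ref{lem:swap} gives, for almost periodic $u$ and
$v$,
$$
\int\lambda\,u\,v\,y
=m_am_b\,u(a)v(b)\int y\;m_{c_0}\Lambda(a,b,c_0)\ .
$$
Hence $\lambda$ is a conditional expectation of the function
$(a,b)\mapsto m_{c_0}\Lambda(a,b,c_0)$ on $M_1$. By~\eqref{eq:markov},
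$\lambda\leq1$, and this is~(1). For~(2), we repeat the argument with $a$
fixed, with $\Omega_b\otimes Y$ in place of $S$ and with $\pi$ trivial, using
the second part of Lemma~\ref{lem:swap}. The case of fixed $b$ is identical.
\end{proof}

For fixed $c_0$, let $H(a,b)\in L^\infty(Y)$ be the map
$c\mapsto f(abc_0)f(abc)$. In $X$ we have
\begin{equation}\label{eq:H}
H_1H_2=P_{00}(c_0)\,F_{abc}F_{bac}\ .
\end{equation}

\begin{lemma}\label{lem:mainterm}
For all $N$ and $c_0$, we have $\int_X\Lambda_{c_0}H_1H_2\geq\delta^4/4$.
\end{lemma}

\begin{proof}
By equivariance, $\int_Y\Lambda(a,b,c_0)H(a,b)$ depends only on $abc_0$. Its
mean over $a$ and $b$ is therefore equal to its mean over $c_0$ for $a=b=1$,
which is
$$
\int_Z\sum_{\theta\in\Theta}
\frac{\bigl(m_cf(c)\one_\theta(1,1,c)\bigr)^2}{p_\theta(1,1)+1/|\Theta|}\ .
$$
The quantities being squared add up to $\delta$ and the denominators add up
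to $2$. By the Cauchy--Schwarz inequality,
$\int\Lambda_{c_0}H_1\geq\delta^2/2$. Since $\int\Lambda_{c_0}\leq1$, the
result follows from Proposition~\ref{prop:two} and (X1).
\end{proof}

\subsection{Proof of Theorem~\ref{th:positive}}
Write $\Pi=F_{abc}F_{acb}F_{bac}F_{bca}$ and assume, for a contradiction, that
$\int\Pi P_{00}=0$. Let $D$ be the indicator of the set where
$\E(P_{00}|\partial)=0$. Then $P_{00}D=0$, and (X2) gives $\Pi\leq D$. Set
$\eta=\delta^4/16$ and let $\varepsilon>0$.

We use the following remark several times. A function on $C_cW$ that is
measurable with respect to $W$ and a finite list $\ell(c)$ of indicators can
be written as $c\mapsto\sum_\theta\one_{\ell(c)=\theta}\,w_\theta$, with
$w_\theta\in L^\infty(W)$. Once such an expression is fixed, the function can
be evaluated at any $c_0\in G$, and its values at $c$ and $c_0$ agree on the
set where $\ell(c)=\ell(c_0)$. If the function takes its values in $[0,1]$,
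we choose the $w_\theta$ with values in $[0,1]$.

\subsubsection{Choice of the sample}
By Lemma~\ref{lem:array}, $D$ is $\CS$-measurable. Choose $n$ and a function
$0\leq D_n\leq1$, measurable with respect to $W$ and the $P_{st}$ with
$s,t\leq n$ and $(s,t)\neq(0,0)$, such that $\psi=|D-D_n|$ satisfies
$\int\psi<\varepsilon$. Let $\one_i(c)\in L^\infty(W_a)$ be the indicators of
the possible values of $(P_{0t}(c))_{1\leq t\leq n}$, and let
$\one'_j(c)\in L^\infty(W_b)$ be those of $(P_{s0}(c))_{1\leq s\leq n}$. Set
$$
g_i=\E(\one_i|\Wb_a)\ ,\qquad g'_j=\E(\one'_j|\Wb_b)\ .
$$
By Lemma~\ref{lem:faces}, $\E(\one_i\one'_j|\Wb)=g_ig'_j$. Thus the functions
\begin{gather*}
\psi_{ij}=\frac{\E(\psi\one_i\one'_j|\Wb)}{g_ig'_j}\ ,\\
r_i(b)=\frac{\E(f(a_0bc)\one_i|\Wb_a)}{g_i}\ ,\qquad
r'_j(a)=\frac{\E(f(ab_0c)\one'_j|\Wb_b)}{g'_j}
\end{gather*}
take their values in $[0,1]$. Here $a_0$ and $b_0$ are the variables of
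$\Omega_{a_0}$ and $\Omega_{b_0}$.

Let $\psi_{ij}^N$ be the conditional expectation of $\psi_{ij}$ given $W$ and
$\zeta$. Let $r'^N_j$ be that of $r'_j(1)$ given $W_b$, $\zeta$ and
$\beta(1,\cdot)$, and let $r_i^N$ be that of $r_i(1)$ given $W_a$, $\zeta$ and
$\beta'(1,\cdot)$. As $N\to\infty$, we have $\psi_{ij}^N\to\psi_{ij}$ by
Lemma~\ref{lem:array}. We also have $r'^N_j\to r'_j(1)$. To see this, apply
Lemma~\ref{lem:sample} to the numerator and to the denominator, using the
extensions $\bigvee_{1\leq s\leq n}L_{st}$, $t\geq0$, of
$\bigvee_{1\leq s\leq n}\Omega_{a_s}$. Similarly $r_i^N\to r_i(1)$. We fix
$N\geq n$ such that
$$
\sum_{i,j}\norm{\psi_{ij}-\psi_{ij}^N}_1<\varepsilon\ ,\qquad
\sum_i\norm{r_i(1)-r_i^N}_1+\sum_j\norm{r'_j(1)-r'^N_j}_1<\varepsilon\eta\ .
$$
This determines $\Lambda$. For $c_0\in G$, define
$$
T=\sum_i\one_i(c_0)\,\frac{\one_i}{g_i}\ ,\qquad
T'=\sum_j\one'_j(c_0)\,\frac{\one'_j}{g'_j}\ .
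$$
These are nonnegative integrable functions on $C_cW_a$ and $C_cW_b$, and
$\E(TT'|\Wb)\leq1$. We estimate in two ways the quantity
$$
I=m_{c_0}\int_X\Lambda_{c_0}\,TT'\,P_{00}(c_0)\,\Pi\ .
$$

\subsubsection{Upper bound}
Where $\Lambda_{c_0}TT'\neq0$, we have $D_n=D_n(c_0)$, and so
$\Pi\leq D\leq D_n(c_0)+\psi$. By (X3), we can take the conditional
expectation on $\Wb$ of the factors other than $\Lambda_{c_0}$. This gives
$$
I\leq m_{c_0}\int\Lambda_{c_0}P_{00}(c_0)D_n(c_0)
+m_{c_0}\int\Lambda_{c_0}\sum_{i,j}\one_i(c_0)\one'_j(c_0)\,\psi_{ij}\ .
$$
By Lemma~\ref{lem:marginal}, the first term is at most
$\int P_{00}D_n\leq\int\psi<\varepsilon$. By the same lemma, replacing
$\psi_{ij}$ by $\psi_{ij}^N$ changes the second term by at most
$\varepsilon$. Where $\Lambda_{c_0}\neq0$, we have
$\psi_{ij}^N=\psi_{ij}^N(c_0)$, which is a function on $W$. One more use of
the lemma bounds the second term by
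$$
\varepsilon+\int\sum_{i,j}\one_i\one'_j\psi_{ij}^N
\leq2\varepsilon+\int\sum_{i,j}\one_i\one'_j\psi_{ij}
=2\varepsilon+\int\psi\ .
$$
Therefore
\begin{equation}\label{eq:upper}
I\leq4\varepsilon\ .
\end{equation}

\subsubsection{Lower bound}
By~\eqref{eq:H}, the integrand of $I$ is the product of $\Lambda_{c_0}$, of
the function $H_1T'F_{acb}$ on $C_aK_b$, and of the function $H_2TF_{bca}$ on
$C_bK_a$. Set $U'=\E(T'F_{acb}|M_1)$ and $U=\E(TF_{bca}|M_2)$. By (X1),
$$
I=m_{c_0}\int\Lambda_{c_0}H_1H_2\,UU'\ .
$$
The function $\phi(t)=\max(0,1-t/\eta)$ is convex and $\eta\inv$-Lipschitz,
and $UU'\geq\eta^2(1-\phi(U)-\phi(U'))$. By Lemma~\ref{lem:mainterm},
\begin{equation}\label{eq:lower}
I\geq\eta^2\bigl(\delta^4/4-J-J'\bigr)\ ,
\end{equation}
where $J=m_{c_0}\int\Lambda_{c_0}H_2\phi(U)$ and
$J'=m_{c_0}\int\Lambda_{c_0}H_1\phi(U')$.

We bound $J'$. In $K_b$, the factors $C_bY$ and $C_cW_b$ are independent over
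$\Omega_b\otimes Y\subset\Wb_b$. So~\eqref{eq:cond} shows that $U'$ is the map
$a\mapsto\E(\rho(a,c_0)|C_bY)$, where
$$
\rho(a,c_0)=\E\bigl(T'f(ab_0c)\big|\Wb_b\bigr)
=\sum_j\one'_j(c_0)\,r'_j(a)\ .
$$
Since $H(a,b)\leq f(abc_0)$, Jensen's inequality gives
$$
J'\leq m_{c_0}m_a\int_{K_b}\Lambda(a,\cdot,c_0)\,f(ab_0c_0)\,
\phi(\rho(a,c_0))\ .
$$
The integrand is an equivariant map of $(a,c_0)$, and so the integral does
not depend on these two variables. We can thus set $a=1$ and keep only the
mean over $c_0$.

Define $R(c)=\sum_j\one'_j(c)\,r'^N_j(c)\in L^\infty(W_b)$. Where
$\Lambda(1,\cdot,c_0)\neq0$, we have $r'^N_j=r'^N_j(c_0)$, and so
$$
\phi(\rho(1,c_0))\leq\phi(R(c_0))+\eta\inv\sum_j|r'_j(1)-r'^N_j|\ .
$$
Applying part~(2) of Lemma~\ref{lem:marginal} to both terms, we obtain
$$
J'\leq\int_{C_cW_b}f(b_0c)\,\phi(R)+\varepsilon\ .
$$
The function $R$ is within $\varepsilon\eta$ in $L^1$ of
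$R_\infty=\sum_j\one'_j\,r'_j(1)$. Moreover, $R_\infty$ is the conditional
expectation of $f(b_0c)$ given $\Wb_b$ and the functions $\one'_j$. Hence
$$
J'\leq\int R_\infty\,\phi(R_\infty)+2\varepsilon\leq\eta+2\varepsilon\ .
$$
The same argument, with $a$ and $b$ exchanged, gives
$J\leq\eta+2\varepsilon$.

Combining these bounds with~\eqref{eq:upper} and~\eqref{eq:lower}, we have
$$
\eta^2\bigl(\delta^4/8-4\varepsilon\bigr)\leq4\varepsilon\ .
$$
This is false for small $\varepsilon$. Theorem~\ref{th:positive} follows, and
with it Theorem~\ref{th:main}.\qed

\section{Unique ergodicity}\label{sec:ue}

We prove Theorem~\ref{th:ue}. As in~\cite{HKM}, the starting point is that
one vertex of a parallelepiped is a continuous function of the others. We
use it to approximate the values of a function along an orbit by multiple
correlation sequences. For nilsequences on $\Z$, such an approximation is due
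to Frantzikinakis~\cite{Fr}.

\begin{proof}[Proof of Theorem~\ref{th:ue}]
Let $X$ be a system of order $d$ and write $k=d+1$. We can assume that $G$
acts faithfully. An iterated commutator of $k$ face transformations, one in
each direction, acts on the coordinate $[k]$ by the corresponding commutator
in $G$ and fixes all other coordinates. Since $X$ has order $d$, this
commutator is trivial. Thus $G$ is nilpotent. The group of homeomorphisms of
$X$ is separable and metrizable in the uniform topology. Replacing $G$ by a
countable dense subgroup changes neither the invariant measures nor the
parallelepipeds nor the orbit closures. So we can assume that $G$ is
countable and amenable. In particular, an invariant measure exists.

Let $x$ have a dense orbit, let $u$ be a real continuous function on $X$, and
let $\varepsilon>0$. On the compact set $\QQ\type k$, the coordinate indexed
by $\emptyset$ is a function of the others. This function has a closed graph,
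and so it is continuous. By the Stone--Weierstrass theorem, $u(x_\emptyset)$
is within $\varepsilon$, uniformly on $\QQ\type k$, of a finite sum of
products $\prod_{\epsilon\neq\emptyset}u_\epsilon(x_\epsilon)$ of continuous
functions.

For $h_1,\dots,h_k\in G$, let $h_\epsilon$ be the product of the $h_i$,
$i\in\epsilon$, in increasing order of $i$. For every $g\in G$, the point
$(gh_\epsilon x\colon\epsilon\subset[k])$ belongs to $\QQ\type k$. Let $m$ be
a left invariant mean. Averaging over the $h_i$, we see that
$g\mapsto u(gx)$ is uniformly within $\varepsilon$ of a finite sum of
functions
$$
v(g)=m_{h_1}\cdots m_{h_k}\prod_{\epsilon\neq\emptyset}
u_\epsilon(gh_\epsilon x)\ .
$$
On the space $C_{h_1}\cdots C_{h_{k-1}}\Omega_{h_k}$, let $T_r^g$ be induced
by $h_r\mapsto gh_r$. These are commuting measure preserving left actions.
Set $F_r=\prod_{\min\epsilon=r}u_\epsilon(h_\epsilon x)$. This function does
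not depend on $h_1,\dots,h_{r-1}$, and each word occurring in it starts with
$h_r$. Therefore
$$
v(g)=\int\prod_{r=1}^kF_r\circ T_1^g\cdots T_r^g\ .
$$
The translates of the $F_r$ generate a separable algebra, and so we can work
on a standard space. By Theorem~\ref{th:ZK}, the averages of $v$ converge
along every left F\o lner sequence. Since $\varepsilon$ is arbitrary, so do
the averages of $g\mapsto u(gx)$. Interlacing two sequences shows that their
limit $\ell(u)$ does not depend on the sequence.

If $(\Phi_N)$ is left F\o lner, then so is $(\Phi_Nt_N)$ for any choice of
$t_N\in G$. It follows that $|\Phi_N|\inv\sum_{g\in\Phi_N}u(gy)$ converges to
$\ell(u)$ uniformly for $y$ in the orbit of $x$, and hence uniformly on $X$.
Thus $\int u\,d\mu=\ell(u)$ for every invariant probability measure $\mu$.
\end{proof}

\appendix
\section{One-sided F\o lner sequences}

The following applies, for example, to the finitely supported permutations of
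$\N$.

\begin{proposition}
Let $G$ be a countably infinite amenable group in which all nontrivial
conjugacy classes are infinite. There exists $A\subset G$, of density $1$
along a left F\o lner sequence, that contains no product $B_1B_2$ with $B_1$
infinite and $|B_2|\geq2$.
\end{proposition}

\begin{proof}
Let $(\Phi_n)$ be left F\o lner and let $g_1,g_2,\dots$ enumerate
$G\setminus\{1\}$. We choose $t_n$ inductively such that, for $r\leq n$, the
sets $\Phi_nt_ng_r^{\pm1}$ are disjoint from $\bigcup_{k\leq n}\Phi_kt_k$.
The conditions with $k<n$ exclude finitely many values of $t_n$. Those with
$k=n$ say that $t_ng_r^{\pm1}t_n\inv\notin\Phi_n\inv\Phi_n$, and they exclude
finitely many cosets of centralizers, which have infinite index. By a lemma
of Neumann~\cite{Ne}, finitely many cosets of subgroups of infinite index do
not cover a group, and so $t_n$ exists.

The set $A=\bigcup_n\Phi_nt_n$ has density $1$ along the left F\o lner
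sequence $(\Phi_nt_n)$, and $A\cap Ag$ is finite for every $g\neq1$. If
$B_1B_2\subset A$ and $x,y$ are distinct elements of $B_2$, then
$B_1y\subset A\cap Ax\inv y$, and so $B_1$ is finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} E.~Ackelsberg, A.~Jamneshan and O.~Shalom. Unique ergodicity of
systems of finite order and the density finite sums theorem in arbitrary
abelian groups. arXiv:2611.09333.

\bibitem{Au} T.~Austin. Non-conventional ergodic averages for several
commuting actions of amenable groups. {\em J. Anal. Math.} {\bf 130} (2016).

\bibitem{CGS} P.~Candela, D.~Gonz\'alez-S\'anchez and B.~Szegedy. An inverse
theorem for all finite abelian groups via nilmanifolds. arXiv:2512.17468.

\bibitem{Fr} N.~Frantzikinakis. Multiple correlation sequences and
nilsequences. {\em Invent. Math.} {\bf 202} (2015).

\bibitem{GGY} E.~Glasner, Y.~Gutman and X.~Ye. Higher order regionally
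proximal equivalence relations for general minimal group actions.
{\em Adv. Math.} {\bf 333} (2018).

\bibitem{GMV} Y.~Gutman, F.~Manners and P.~Varj\'u. The structure theory of
nilspaces III: inverse limit representations and topological dynamics.
{\em Adv. Math.} {\bf 365} (2020).

\bibitem{Ho} B.~Host. A short proof of a conjecture of Erd\H os proved by
Moreira, Richter and Robertson. {\em Discrete Anal.} (2019).

\bibitem{HKM} B.~Host, B.~Kra and A.~Maass. Nilsequences and a structure
theorem for topological dynamical systems. {\em Adv. Math.} {\bf 224} (2010).

\bibitem{Ka} O.~Kallenberg. {\em Probabilistic Symmetries and Invariance
Principles.} Springer, 2005.

\bibitem{KMRR1} B.~Kra, J.~Moreira, F.~K.~Richter and D.~Robertson. Infinite
sumsets in sets with positive density. {\em J. Amer. Math. Soc.} {\bf 37}
(2024).

\bibitem{KMRR2} B.~Kra, J.~Moreira, F.~K.~Richter and D.~Robertson. Problems
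on infinite sumset configurations in the integers and beyond.
{\em Bull. Amer. Math. Soc.} {\bf 62} (2025).

\bibitem{MRR} J.~Moreira, F.~K.~Richter and D.~Robertson. A proof of a sumset
conjecture of Erd\H os. {\em Ann. of Math.} {\bf 189} (2019).

\bibitem{Ne} B.~H.~Neumann. Groups covered by permutable subsets.
{\em J. London Math. Soc.} {\bf 29} (1954).

\bibitem{Ta} T.~Tao. A correspondence principle between (hyper)graph theory
and probability theory, and the (hyper)graph removal lemma.
{\em J. Anal. Math.} {\bf 103} (2007).

\bibitem{ZK} P.~Zorin-Kranich. Norm convergence of multiple ergodic averages
on amenable groups. {\em J. Anal. Math.} {\bf 130} (2016).

\end{thebibliography}

\end{document}
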